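\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fR}{\mathfrak R}
\newcommand{\sR}{\mathscr R}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{On words in symmetries in type $II_1$ von Neumann algebras}
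\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w(x,y)$ be a non-trivial group word whose exponent sums are both zero or both non-zero. We prove that each unitary in a type $II_1$ von Neumann algebra $\sR$ has the form $w(R_1R_2,R_3R_4)$, where the $R_j$ are symmetries of trace zero. The words $xy$ and $xyx^{-1}y^{-1}$ give the recent four-symmetry and commutator theorems of Wang, Wang and Zhang. It follows that \emph{every} non-trivial word map is surjective on the unitary group of $\sR$. We also show that every unitary is a product of unitaries of orders $n_1,\dots,n_d$ if and only if $\sum(1-1/n_j)\ge2$, and that every unitary is a product of symmetries of traces $t_1,\dots,t_k$ if and only if $\sum|t_j|\le k-4$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{symmetry} is a self-adjoint unitary. The problem of factoring unitaries into symmetries goes back to Kadison's work \cite{kadison-unitary} on the unitary groups of factors. Halmos and Kakutani \cite{hk} found that four symmetries suffice on an infinite-dimensional Hilbert space and that three do not, and Fillmore \cite{fillmore} extended the bound four to properly infinite von Neumann algebras. For $II_1$ factors, Broise \cite{broise} proved that finitely many suffice, and the work of Dowerk and Thom \cite{dt} gives the bound sixteen. Bhat, Nayak and Shankar \cite{bns} obtained the bound six in all type $II_1$ algebras. They showed that products of four symmetries are norm-dense while products of three are not, and asked whether four always suffice. Wang, Wang and Zhang \cite{wwz} have recently answered this question. They prove that every unitary in a type $II_1$ algebra is a commutator of two unitaries, and deduce that it is a product of four symmetries of trace zero.

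Each of these two theorems says that one particular equation $w(X_1,\dots,X_d)=U$ is solvable for every unitary $U$. The corresponding problem for an arbitrary word is well known for matrices, where Larsen has conjectured that every non-trivial word map is surjective on $SU(n)$ for large $n$. Elkasapy and Thom \cite{et} proved surjectivity for infinitely many $n$ when $w$ lies outside the second derived subgroup of the free group. Schneider and Thom \cite{st} proved an approximate version for all words, which gives surjectivity on the unitary groups of tracial ultraproducts of matrix algebras. Our aim is to solve such equations exactly, in every type $II_1$ algebra, and with symmetries as the unknowns.

For a type $II_1$ von Neumann algebra $\sR$, we prove the following.
\begin{enumerate}[(i)]
\item {[}Theorem \ref{thm:words}{]} Let $w(x,y)$ be a non-trivial word whose exponent sums are both zero or both non-zero. Every unitary in $\sR$ equals $w(R_1R_2,R_3R_4)$ for some symmetries $R_1,\dots,R_4$ of trace zero.
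\item {[}Corollary \ref{cor:words}{]} Every non-trivial word, in any number of letters, is surjective on the unitary group of $\sR$.
\item {[}Theorem \ref{thm:orders}{]} Every unitary in $\sR$ is a product $X_1\cdots X_d$ of unitaries with $X_j^{n_j}=I$ if and only if $\sum_j(1-1/n_j)\ge2$. For example, three unitaries of order three suffice.
\item {[}Theorem \ref{thm:traces}{]} Every unitary in $\sR$ is a product of symmetries of traces $t_1,\dots,t_k$ if and only if $\sum_j|t_j|\le k-4$.
\end{enumerate}

\medskip
\noindent{\bf Notation}: We write $\cU(\sR)$ for the unitary group of $\sR$ and $\tau$ for its center-valued trace. The hyperfinite $II_1$ factor, which embeds unitally in every type $II_1$ algebra, is $\fR$. The bracket $[X,Y]$ always means $XY-YX$. A unitary $X$ is \emph{balanced of order $n$} if $X^n=I$ and $\tau(X^r)=0$ for $0<r<n$. For $n=2$ this describes the symmetries of trace zero. The free group on $x_1,\dots,x_d$ is $\F_d$. For a finite set $Q$, we write $M_Q(\sN)$ for the matrices over $\sN$ indexed by $Q$, and $e_{p,q}$ for the scalar matrix units.
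\medskip

Results (i)--(iii) come from one criterion, Theorem \ref{thm:main}, whose proof is independent of \cite{wwz}. Scalar unitaries are obtained from representations of a virtually nilpotent group, much as they are obtained from rotation algebras in \cite{bns}. The use of nilpotent quotients and Fox derivatives follows \cite{et,st}. We then take a direct sum of solutions for several nearby scalars and couple the summands weakly. Second-order perturbation theory shows that the effect on $w$ is governed by a quadratic map, and we choose the coupling so that this map has a surjective derivative. All of this takes place in a Banach subalgebra whose commutators are controlled by finitely many unitaries, and these unitaries are built into the coupling. The open mapping theorem then gives exact solutions, and a maximality argument completes the proof.

The article closes with two questions about the words in symmetries that our criterion leaves undecided.

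\section{Commutators in a weighted subalgebra of a $II_1$ factor}
\label{sec:alg}

Let $\sN$ be a $II_1$ factor and $V_1,\dots,V_L\in\cU(\sN)$. For $g\in\F_L$, let $|g|$ be its length and $V_g$ its value at $(V_1,\dots,V_L)$. Let $\fA$ consist of the operators $A=\sum_g c_gV_g$ with $\sum_g|c_g|(1+|g|)<\infty$, and let $\|A\|_\fA$ be the infimum of these sums. As a quotient of a weighted group algebra, $\fA$ is a unital Banach $*$-algebra with isometric involution, and $\|A\|\le\|A\|_\fA$. Put
$$\fA_0:=\Big\{\sum_{l=1}^L(V_lA_lV_l^*-A_l):A_l\in\fA\Big\}.$$
With the quotient norm $\inf\sum_l\|A_l\|_\fA$, this is a Banach space continuously embedded in $\fA$.

For a positive integer $m$, give $\fB:=M_m(\fA)$ the submultiplicative norm $\|X\|_\fA:=\sum_{j,k}\|X_{jk}\|_\fA$, and put $\Tr X:=\sum_jX_{jj}\in\fA$. We shall solve our equations in the Banach space
$$\fB_0:=\{X\in\fB:\Tr X\in\fA_0\},\qquad \|X\|_0:=\|X\|_\fA+\|\Tr X\|_{\fA_0}.$$
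The weight $1+|g|$ is chosen for the sake of the next estimate.

\begin{lem}
\label{lem:comm}
For $X,Y\in\fB$ we have $[X,Y]\in\fB_0$ and $\|[X,Y]\|_0\le4\|X\|_\fA\|Y\|_\fA$.
\end{lem}
\begin{proof}
Let $g,h\in\F_L$ with $|g|\le|h|$. We pass from $gh$ to $hg$ by moving the letters of $g$, one at a time, from the left end to the right end. Each move changes the value by $\pm(V_lBV_l^*-B)$, where $B$ is the value of a word of length at most $|g|+|h|$. Hence
$$\|[V_g,V_h]\|_{\fA_0}\le|g|(1+|g|+|h|)\le2(1+|g|)(1+|h|).$$
By bilinearity and completeness, $\|[A,B]\|_{\fA_0}\le2\|A\|_\fA\|B\|_\fA$ for $A,B\in\fA$. Now use $\Tr[X,Y]=\sum_{j,k}[X_{jk},Y_{kj}]$.
\end{proof}

We need a theorem of Fack and de la Harpe \cite{fdh}: there is an absolute constant $C_0$ such that every element $A$ of a finite von Neumann algebra with $\tau(A)=0$ is a sum of ten commutators $[A_k,B_k]$ with $\|A_k\|\|B_k\|\le C_0\|A\|$.

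\begin{lem}
\label{lem:encode}
Let $K\in M_m(\sN)$ have trace zero and at most $r$ non-zero entries. There is a list of $4r+80$ unitaries in $\sN$ such that, whenever they all occur among $V_1,\dots,V_L$, we have $K\in\fB_0$ and $\|K\|_0\le C\|K\|$. Here $C$ depends only on $m$.
\end{lem}
\begin{proof}
Each $A\in\sN$ is a linear combination of four unitaries with coefficients of modulus at most $\|A\|$. If these occur among the $V_l$, then $\|A\|_\fA\le8\|A\|$. Apply this to the non-zero entries of $K$, and to the twenty operators which express $\Tr K$ as a sum of ten commutators. The estimate for commutators in $\fA$ from the preceding proof gives the assertion.
\end{proof}

We also record a quantitative form of the open mapping theorem of Graves \cite{graves}.

\begin{lem}
\label{lem:graves}
Let $T:\cV\to\cH$ be a bounded linear map of real Banach spaces such that each $h\in\cH$ has a preimage of norm at most $\kappa\|h\|$. Let $F$ be an $\cH$-valued $C^1$ map with $\|dF(v)-T\|\le1/(2\kappa)$ on the closed ball $\|v-v^0\|\le r$. Then the image of this ball contains every $h$ with $\|h-F(v^0)\|\le r/(2\kappa)$.
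\end{lem}
\begin{proof}
Choose $v^{k+1}$ so that $T(v^{k+1}-v^k)=h-F(v^k)$ and $\|v^{k+1}-v^k\|\le\kappa\|h-F(v^k)\|$. By the mean value inequality, each step at least halves $\|h-F(v^k)\|$. So the sequence stays in the ball and converges to a preimage of $h$.
\end{proof}

\section{Values of words in a type $II_1$ von Neumann algebra}

\subsection{Decomposition of a scalar unitary}
Let $w=x_{j_1}^{\epsilon_1}x_{j_2}^{\epsilon_2}\cdots\in\F_d$, with $\epsilon_k=\pm1$, and let $w_k$ be the product of its first $k$ letters. In the group ring of $\F_d$, put
$$\Delta_j:=\sum_{k:\,j_k=j}(w_{k-1}-w_k)=(\partial_{x_j}w)(1-x_j),$$
where $\partial_{x_j}$ is the Fox derivative \cite{fox}.

\begin{definition}
A \emph{model for $w$ of orders $(n_1,\dots,n_d)$} is a virtually nilpotent group $\Gamma$, with generators $\gamma_1,\dots,\gamma_d$ and a central subgroup $Z$, such that:
\begin{enumerate}
\item[(M1)] $\gamma_j$ has the finite order $n_j$ both in $\Gamma$ and in $G:=\Gamma/Z$;
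\item[(M2)] $w(\gamma_1,\dots,\gamma_d)$ lies in $Z$ and has infinite order;
\item[(M3)] the right ideal of $\R G$ generated by the images of $\Delta_1,\dots,\Delta_d$ contains a non-zero element supported in a torsion-free nilpotent subgroup of $G$.
\end{enumerate}
\end{definition}

Fix $w$ and a model for the rest of this section. We call a unitary in a type $II_1$ algebra a \emph{$w$-value} if it equals $w(X_1,\dots,X_d)$ with each $X_j$ balanced of order $n_j$ in that algebra. Unitary conjugates of $w$-values are $w$-values.

Let $f=\sum_gf_g\,g$ be as in (M3), and let $S$ be its support. A torsion-free nilpotent group has a total order invariant under left and right multiplication. Fix such an order on the subgroup in (M3). After multiplying $f$ on the right by a group element, we may assume that the largest element of $S$ is the identity $e$. Let $s$ be the smallest element of $S$.

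The group $G$ is finitely generated and virtually nilpotent, hence residually finite. Fix a finite quotient $Q$ of $G$ in which each $\gamma_j$ still has order $n_j$, and into which the set of products of three elements of $S\cup S^{-1}$ injects. Let $\pi$ be the left regular representation of $Q$, regarded as a representation of $\Gamma$. Choose a lift $\tilde g\in\Gamma$ of each $g\in G$, with $\tilde e=e$. By (M2) and the divisibility of $\R$, there is a homomorphism $\phi:Z\to\R$ with $\phi(w(\gamma_1,\dots,\gamma_d))=1$.

\begin{lem}
\label{lem:scalar}
For every $II_1$ factor $\sN$ and $\theta\in\R$, there is a homomorphism $\sigma_\theta:\Gamma\to\cU(\sN)$ with $\sigma_\theta(z)=e^{i\theta\phi(z)}I$ for $z\in Z$. The representation $\rho_\theta:=\pi\otimes\sigma_\theta$ in $M_Q(\sN)$ sends $\gamma_j$ to a balanced unitary of order $n_j$, and sends $w(\gamma_1,\dots,\gamma_d)$ to $e^{i\theta}I$. In particular, every scalar unitary in a $II_1$ factor is a $w$-value.
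\end{lem}
\begin{proof}
The function equal to $e^{i\theta\phi}$ on $Z$ and to $0$ elsewhere is positive definite and conjugation invariant on $\Gamma$. Its GNS representation generates a finite von Neumann algebra with separable predual, which is injective because $\Gamma$ is amenable. By Connes' theorem \cite{connes}, such an algebra embeds unitally in $\fR$, and hence in $\sN$. This gives $\sigma_\theta$. The other assertions hold because $\pi$ is trivial on $Z$, the matrix $\pi(\gamma_j^r)$ has trace zero for $0<r<n_j$, and every $II_1$ factor has the form $M_Q(\sN)$.
\end{proof}

\subsection{Decomposition of a unitary with clustered spectrum}
We shall couple many of the representations $\rho_\theta$ along the edges of a finite graph, which we describe first. Choose an integer $J\ge4$ so large that
$$(J-3)^2|Q|^2\ge L,\qquad\text{where}\quad N:=2J|Q|,\quad L:=N(d+4|Q|^2)+80.$$
This is possible because $L$ grows linearly in $J$. Rescale $f$ so that $J\sum_gf_g^2=1$.

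Let $\cI_+$ and $\cI_-$ be disjoint copies of $Q\times\{1,\dots,J\}$. Their union $\cI$ has $N$ elements. Let $\varsigma$ be a permutation of the set $Q$ with a single cycle. For $a=(a_0,j)\in\cI_+$ and $b=(b_0,k)\in\cI_-$, define
$$p_{ab}:=\begin{cases}\varsigma(b_0)&\text{if }j=k=2,\\ b_0&\text{otherwise,}\end{cases}\qquad
p_{ba}:=\begin{cases}\varsigma(a_0)&\text{if }j=k=3,\\ a_0&\text{otherwise.}\end{cases}$$
Our graph has vertex set $\cI\times Q$. For each pair $(a,b)\in\cI_+\times\cI_-$ it has one edge, which joins $(a,p_{ab})$ to $(b,p_{ba})$. Every vertex has degree $J$. We \emph{mark} $L$ of the $(J-3)^2|Q|^2$ edges with $j,k\ge4$, and number them from $1$ to $L$.

The unmarked edges connect all the vertices. To see this, label $((a_0,j),p)\in\cI_+\times Q$ by $(a_0,p)$, and label $((b_0,k),p)\in\cI_-\times Q$ by $(p,b_0)$. The edges with $j=1$ or $k=1$ connect all vertices with the same label. The edges with $j=k=2$ and $j=k=3$ apply $\varsigma$ to the second and first coordinate of the label, respectively.

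Now let $\sN$ be a $II_1$ factor, and view $M_{\cI\times Q}(\sN)$ as block matrices indexed by $\cI$, with blocks in $M_Q(\sN)$. Given real numbers $(\theta_\mu)_{\mu\in\cI}$, put
$$\rho:=\bigoplus_{\mu\in\cI}\rho_{\theta_\mu},\qquad\Lambda:=\bigoplus_{\mu\in\cI}e^{i\theta_\mu}I,\qquad\beta\cdot X:=\rho(\beta)X\rho(\beta)^*\quad(\beta\in\Gamma).$$
Let $V_1,\dots,V_L$ be any list of unitaries in $\sN$ which includes the $Nd$ unitaries $\sigma_{\theta_\mu}(\gamma_j)$. Form $\fA$, $\fB=M_{\cI\times Q}(\fA)$ and $\fB_0$ as in Section \ref{sec:alg}.

In this subsection, a \emph{constant} may depend on $w$, its model, and the algebraic and combinatorial choices made for them. It may {\bf not} depend on $\sN$, the $\theta_\mu$, the $\sigma_{\theta_\mu}$ or the $V_l$. For instance, $\|\rho(\beta)\|_\fA$ is bounded by a constant for each fixed $\beta\in\Gamma$.

Write $f=\sum_j\Delta_j\sum_rb_{j,r}\,g_{j,r}$ with $b_{j,r}\in\R$ and $g_{j,r}\in G$. For $\xi\in\fB$, put
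$$U_j:=\prod_r\exp(b_{j,r}\,\tilde g_{j,r}\cdot\xi),\qquad X_j:=U_j\rho(\gamma_j)U_j^{-1},\qquad W(\xi):=w(X_1,\dots,X_d).$$
If $\xi$ is skew-adjoint, then $W(\xi)$ is a $w$-value. Reading the prefixes $w_k$ in $\Gamma$, we have
$$\rho(w_{k-1})X_{j_k}^{\epsilon_k}\rho(w_k)^{-1}=(w_{k-1}\cdot U_{j_k})(w_k\cdot U_{j_k}^{-1}).$$
Multiplying these identities gives
\begin{equation}
\label{eq:W}
W(\xi)=\Big(\prod_{k=1}^{\ell}\exp(c_k\,\beta_k\cdot\xi)\Big)\Lambda,
\end{equation}
where $c_k\in\R$ and $\beta_k\in\Gamma$ are fixed, and the image of $\sum_kc_k\beta_k$ in $\R G$ is $f$.

Let $\cE$ be the projection of $\fB$ onto its block-diagonal part. It preserves $\Tr$, so it is contractive on $\fB_0$. Let $\cV\subseteq\fB$ consist of the matrices supported on the blocks in $\cI_+\times\cI_-$. Let $\cH$ consist of the self-adjoint block-diagonal elements of $\fB_0$, with the norm $\|\cdot\|_0$. We regard both as real Banach spaces. For $v\in\cV$, define
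$$\Theta(v):=\cE[v,v^*],\qquad D_0v:=\sum_{g\in S}f_g\,\tilde g\cdot v,\qquad F_0(v):=\Theta(D_0v).$$
The block of $\Theta(v)$ at $a\in\cI_+$ is $\sum_bv_{ab}v_{ab}^*$, and its block at $b\in\cI_-$ is $-\sum_av_{ab}^*v_{ab}$. By Lemma \ref{lem:comm}, $\Theta$ and $F_0$ are quadratic maps from $\cV$ to $\cH$ with norms bounded by a constant.

Finally, define $v^0\in\cV$ by
$$v^0_{ab}:=e_{p_{ab},p_{ba}}\otimes u_{ab},$$
where $u_{ab}=V_l$ on the $l$-th marked edge and $u_{ab}=I$ on the unmarked edges. Let $\Sigma$ be the block-diagonal matrix equal to $I$ on $\cI_+$ and to $-I$ on $\cI_-$.

\begin{lem}
\label{lem:onto}
We have $F_0(v^0)=\Sigma$. There is a constant $\kappa$ such that each $h\in\cH$ has a preimage under $T:=dF_0(v^0)$ of norm at most $\kappa\|h\|_0$.
\end{lem}
\begin{proof}
Fix an edge $(a,b)$, and write $p=p_{ab}$, $p'=p_{ba}$, $u=u_{ab}$. The block $(a,b)$ of $D_0v^0$ is
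$$Y=\sum_{g'\in S}f_{g'}\,e_{g'p,\,g'p'}\otimes u_{g'},$$
where the $u_{g'}$ are unitaries and $u_e=u$. Since $S$ injects into $Q$,
$$YY^*=\sum_{g\in S}f_g^2\,e_{gp,gp}\otimes I,\qquad Y^*Y=\sum_{g\in S}f_g^2\,e_{gp',gp'}\otimes I.$$
Every vertex has degree $J$, and $J\sum f_g^2=1$. Summing over the edges therefore gives $F_0(v^0)=\Sigma$.

For $q\in Q$ and $A\in\fA$, place $e_{q,p'}\otimes Au$ in the block $(a,b)$, and put
$$\dot v:=(f_sf_e)^{-1}\,\tilde s^{-1}\cdot(e_{q,p'}\otimes Au).$$
Its norm is at most a constant times $\|A\|_\fA$. The matrix $D_0\dot v$ is supported on the block $(a,b)$, where it has the form
$$\dot Y=\sum_{g\in S}e_{gs^{-1}q,\,gs^{-1}p'}\otimes B_g,\qquad B_s=f_e^{-1}Au.$$
The block of $T\dot v$ at $a$ is $\dot YY^*+Y\dot Y^*$, its block at $b$ is $-(Y^*\dot Y+\dot Y^*Y)$, and its other blocks vanish.

A pair $(g,g')$ contributes to $\dot YY^*$ only if $gs^{-1}=g'$ in $Q$, and hence in $G$. As $gs^{-1}\ge e\ge g'$, this forces $g=s$ and $g'=e$. Thus
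$$\dot YY^*=e_{q,p}\otimes A.$$
A pair $(g,g')$ contributes to $Y^*\dot Y$ only if $qp^{-1}=sg^{-1}g'$ in $Q$. So $Y^*\dot Y=0$ if $qp^{-1}$ is outside the image of $P:=sS^{-1}S$. If $q=p$, then again only $(s,e)$ contributes, and $Y^*\dot Y=e_{p',p'}\otimes u^*Au$.

It follows that the range of $T$ contains the following elements, with preimages of norm at most a constant times $\|A\|_\fA$:
\begin{enumerate}
\item[(1)] $e_{q,p}\otimes A+e_{p,q}\otimes A^*$ in any single diagonal block, for any $p\ne q$ and $A\in\fA$;
\item[(2)] for any edge $(a,b)$ and $A=A^*\in\fA$, the diagonal matrix with the entry $A$ at the vertex $(a,p_{ab})$, the entry $-u_{ab}^*Au_{ab}$ at $(b,p_{ba})$, and zeros elsewhere.
\end{enumerate}
For (2), take $q=p$ and use $A/2$. For (1), note that all elements of $P$ are $\le e$, and that $P\cup P^{-1}$ injects into $Q$. So at least one of $qp^{-1}$ and $pq^{-1}$ lies outside the image of $P$. After interchanging $p$ with $q$ and $A$ with $A^*$ if necessary, we may assume that $qp^{-1}$ does. For a block $a\in\cI_+$, we then use any edge at the vertex $(a,p)$. For a block in $\cI_-$, the same computation applies to the adjoints, since $(v^0_{ab})^*=e_{p_{ba},p_{ab}}\otimes u_{ab}^*$ and the $f_g$ are real.

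Now let $h\in\cH$. Taking self-adjoint parts, we can write $\Tr h=\sum_l(V_lA_lV_l^*-A_l)$ with $A_l=A_l^*$ and $\sum_l\|A_l\|_\fA\le2\|h\|_0$. Subtract elements of type (1) from $h$ to remove its off-diagonal entries. Then subtract, for each $l$, the element of type (2) for the $l$-th marked edge with $A=V_lA_lV_l^*$. What remains is a diagonal matrix with self-adjoint entries whose sum is zero. Working inward from the leaves of a spanning tree of unmarked edges, we write it as a sum of elements of type (2). The number of steps is bounded by a constant, and each $A$ used has norm at most a constant times $\|h\|_0$.
\end{proof}

The next lemma shows that $F_0$ describes the effect of a weak coupling when the $\theta_\mu$ are close together. The computation is the usual one for the repulsion of nearby eigenvalues.

\begin{lem}
\label{lem:expand}
Let $0<\eta\le\delta\le1$. Suppose that $\eta\le|\theta_\mu-\theta_\nu|\le\delta$ for $\mu\ne\nu$, and that $\theta_a>\theta_b$ for all $a\in\cI_+$ and $b\in\cI_-$. Then for $0<t\le t_\eta$ there is a $C^1$ map $F_t$ from $\{v\in\cV:\|v-v^0\|_\fA<1\}$ to $\cH$ such that, for all $v$ in this ball,
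\begin{enumerate}[(i)]
\item $\exp(it^2F_t(v))\Lambda$ is a $w$-value;
\item $\|F_t(v)-F_0(v)\|_0+\|dF_t(v)-dF_0(v)\|\le C_1\delta+C_\eta t$.
\end{enumerate}
Here $C_1$ is a constant, and $t_\eta,C_\eta>0$ depend only on $\eta$ and on constants.
\end{lem}
\begin{proof}
We first block-diagonalize $W(\xi)$. Put $D\xi:=\sum_kc_k\,\beta_k\cdot\xi$. The map $D$ acts on each block separately and commutes with adjoints. For $\zeta,\xi\in\ker\cE$ in a ball of small constant radius, \eqref{eq:W} and the Baker--Campbell--Hausdorff formula give
\begin{align*}
e^\zeta W(\xi)e^{-\zeta}&=e^\zeta\Big(\prod_k\exp(c_k\,\beta_k\cdot\xi)\Big)e^{-\Lambda\zeta\Lambda^*}\Lambda\\
&=\exp\big(\zeta-\Lambda\zeta\Lambda^*+D\xi+\Psi(\zeta,\xi)\big)\Lambda.
\end{align*}
Here $\Psi$ is the sum of the terms of degree $j\ge2$. In Dynkin's form, the term of degree $j$ is a real linear combination of iterated commutators of the exponents, and the sum of the moduli of its coefficients grows at most exponentially in $j$. By Lemma \ref{lem:comm}, the series converges \emph{in $\fB_0$} on a ball of constant radius. Thus $\Psi$ is a holomorphic $\fB_0$-valued map, and $\|\Psi(\zeta,\xi)\|_0$ is at most a constant times $(\|\zeta\|_\fA+\|\xi\|_\fA)^2$.

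The map $\mathcal L\zeta:=\Lambda\zeta\Lambda^*-\zeta$ multiplies the block $(\mu,\nu)$ by $e^{i(\theta_\mu-\theta_\nu)}-1$. It is therefore invertible on $\ker\cE$, with $\|\mathcal L^{-1}\|\le2/\eta$. The exponent above is block diagonal exactly when
$$\zeta=\mathcal L^{-1}\big(D\xi+(1-\cE)\Psi(\zeta,\xi)\big).$$
Let $r$ be a sufficiently small constant multiple of $\eta$, and let $\|\xi\|_\fA$ be less than a sufficiently small constant multiple of $\eta r$. By Cauchy's estimates, the right-hand side is then a contraction of the ball $\|\zeta\|_\fA\le r$ into itself. Its fixed point $\zeta(\xi)$ is the uniform limit of the iterates starting at $0$. So it is holomorphic in $\xi$, and it is skew-adjoint when $\xi$ is. With $\Phi(\xi):=\cE\Psi(\zeta(\xi),\xi)$, we obtain
\begin{equation}
\label{eq:diag}
e^{\zeta(\xi)}W(\xi)e^{-\zeta(\xi)}=e^{\Phi(\xi)}\Lambda.
\end{equation}
The map $\Phi$ is holomorphic and bounded into $\fB_0$ on a ball, where the radius and the bound depend only on $\eta$ and on constants. It preserves skew-adjointness and has no constant or linear term.

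We next compute its quadratic term $\Phi_2$. Put $Y=D\xi$. The linear term of $\zeta(\xi)$ is $\zeta_1=\mathcal L^{-1}Y$, so $\Lambda\zeta_1\Lambda^*=\zeta_1+Y$. The quadratic part of the Baker--Campbell--Hausdorff formula gives
\begin{equation}
\label{eq:phi2}
\Phi_2(\xi)=\tfrac12\cE[\zeta_1,Y]+\tfrac12\sum_{k<k'}c_kc_{k'}\,\cE[\beta_k\cdot\xi,\beta_{k'}\cdot\xi].
\end{equation}
Suppose that $\xi$ is skew-adjoint, so that $Y_{\nu\mu}=-Y_{\mu\nu}^*$. Since
$$(e^{ix}-1)^{-1}-(e^{-ix}-1)^{-1}=-i\cot(x/2),$$
the block at $\mu$ of the first term in \eqref{eq:phi2} is
$$\frac i2\sum_{\nu\ne\mu}\cot\Big(\frac{\theta_\mu-\theta_\nu}2\Big)Y_{\mu\nu}Y_{\mu\nu}^*.$$

For $v\in\cV$, define a skew-adjoint matrix $\xi(v)$ by
$$\xi(v)_{ab}:=\Big(2\tan\frac{\theta_a-\theta_b}2\Big)^{1/2}v_{ab},\qquad\xi(v)_{ba}:=-\xi(v)_{ab}^*\qquad(a\in\cI_+,\ b\in\cI_-),$$
with all other blocks zero. Put
$$F_t(v):=(it^2)^{-1}\Phi(t\,\xi(v)).$$
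For $t_\eta$ small enough, this is defined on the required ball, and (i) follows from \eqref{eq:diag}.

For $\xi=\xi(v)$, the first term in \eqref{eq:phi2} is exactly $i\Theta(Dv)$. The second is a quadratic map of $v$ into $\fB_0$ with norm $O(\delta)$, by Lemma \ref{lem:comm} and the bound $\|\xi(v)\|_\fA^2\le8\delta\|v\|_\fA^2$. Write $\beta_k=z_k\tilde g_k$ with $z_k\in Z$. On the block $(a,b)$ we have
$$\beta_k\cdot v=e^{i(\theta_a-\theta_b)\phi(z_k)}\,\tilde g_k\cdot v.$$
Since $\sum_kc_k\,\tilde g_k\cdot v=D_0v$, it follows that $\|D-D_0\|=O(\delta)$ on $\cV$. Hence the quadratic map $v\mapsto-i\Phi_2(\xi(v))-F_0(v)$ has norm at most a constant times $\delta$. By Cauchy's estimates, the terms of $\Phi$ of degree at least three contribute at most $C_\eta t$ to $F_t$ and its derivative. This proves (ii).
\end{proof}

\begin{prop}
\label{prop:local}
There is $\delta>0$ such that, for all real $\alpha_1<\dots<\alpha_N<\alpha_1+\delta$, there is $\varepsilon>0$ with the following property. Let $E_1,\dots,E_N$ be equivalent projections with sum $I$ in a $II_1$ factor $\sM$. If $H=H^*\in\sM$ commutes with them and $\|H-\sum_\mu\alpha_\mu E_\mu\|\le\varepsilon$, then $e^{iH}$ is a $w$-value.
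\end{prop}
\begin{proof}
Since $F_0$ is quadratic with norm bounded by a constant, there is a constant $r\in(0,1)$ such that $\|dF_0(v)-T\|\le1/(4\kappa)$ for $\|v-v^0\|_\fA\le r$. Choose $\delta\in(0,1]$ with $C_1\delta\le r/(8\kappa)$. Given the $\alpha_\mu$, let $2\eta$ be their smallest gap, and choose $t\in(0,t_\eta]$ with $C_\eta t\le r/(8\kappa)$ and $2t^2\le\eta$. Let $C$ be given by Lemma \ref{lem:encode} for $m=N|Q|$, and put $\varepsilon:=t^2r/(8\kappa C)$.

Index the $\alpha_\mu$ and $E_\mu$ by $\cI$, assigning the larger half of the $\alpha_\mu$ to $\cI_+$. Identify $\sM$ with $M_{\cI\times Q}(\sN)$ so that the $E_\mu$ are the block projections. Put
$$\alpha:=\tau\Big(H-\sum_\mu\alpha_\mu E_\mu\Big),\qquad K:=H-\sum_\mu(\alpha_\mu+\alpha)E_\mu,\qquad\theta_\mu:=\alpha_\mu+\alpha\mp t^2\quad(\mu\in\cI_\pm).$$
The $\theta_\mu$ satisfy the hypotheses of Lemma \ref{lem:expand}. The matrix $K$ is block diagonal, so it has at most $N|Q|^2$ non-zero entries. It has trace zero and norm at most $2\varepsilon$. Let $V_1,\dots,V_L$ consist of the $Nd$ unitaries $\sigma_{\theta_\mu}(\gamma_j)$ and the $4N|Q|^2+80$ unitaries which Lemma \ref{lem:encode} provides for $K$. Then $K\in\cH$ and $\|t^{-2}K\|_0\le r/(4\kappa)$.

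By Lemmas \ref{lem:onto} and \ref{lem:expand}, we have $\|F_t(v^0)-\Sigma\|_0\le r/(4\kappa)$, and $\|dF_t(v)-T\|\le1/(2\kappa)$ for $\|v-v^0\|_\fA\le r$. Lemma \ref{lem:graves} yields $v$ with $F_t(v)=\Sigma+t^{-2}K$. Therefore
$$e^{iH}=\exp\big(i(t^2\Sigma+K)\big)\Lambda=\exp(it^2F_t(v))\Lambda$$
is a $w$-value.
\end{proof}

\subsection{Decomposition of an arbitrary unitary}

\begin{thm}
\label{thm:main}
Suppose that $w\in\F_d$ has a model of orders $(n_1,\dots,n_d)$. Then every unitary $U$ in a type $II_1$ von Neumann algebra $\sR$ equals $w(X_1,\dots,X_d)$, where $X_j\in\sR$ is balanced of order $n_j$.
\end{thm}
\begin{proof}
\noindent{\bf Case I:} $\sR$ is a factor.

Call a non-zero projection $E$ \emph{good} if it commutes with $U$ and $UE$ is a $w$-value in $E\sR E$. We first show that a good projection exists. If $U$ has an eigenvalue, its eigenprojection is good by Lemma \ref{lem:scalar}. Otherwise $U=e^{iH}$, where $H$ is self-adjoint and has no eigenvalues. The spectrum of $H$ then has no isolated points, so it contains points $\alpha_1<\dots<\alpha_N<\alpha_1+\delta$. Take $\varepsilon$ from Proposition \ref{prop:local}. The spectral distribution of $H$ is atomless, so there are disjoint Borel subsets of the intervals $[\alpha_\mu-\varepsilon,\alpha_\mu+\varepsilon]$ with equal positive measure. By Proposition \ref{prop:local}, the sum of their spectral projections is good.

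Take a maximal orthogonal family of good projections. Its sum is $I$, since otherwise the preceding paragraph would apply in the complementary corner. The strong sums of the solutions in the individual corners are balanced unitaries $X_j$ with $w(X_1,\dots,X_d)=U$.

\smallskip
\noindent{\bf Case II:} $\sR$ is arbitrary.

As in \cite{wwz}, we disintegrate over the center. The assertion passes to direct sums, so we may assume that $\sR$ has a faithful normal tracial state. The subalgebra generated by $U$ and a unital copy of $\fR$ is then of type $II_1$ with separable predual. An element with zero center-valued trace in this subalgebra is a sum of commutators, so it also has zero center-valued trace in $\sR$. We may therefore assume that $\sR$ has separable predual.

In the trace representation, write $\sR=\int_\Omega^\oplus\sR_x$ and $U=\int_\Omega^\oplus U_x$ over a standard probability space. After removing a null set, we may assume that the $\sR_x$ are $II_1$ factors on a fixed separable Hilbert space. We may also assume that the $U_x$, unit trace vectors for the $\sR_x$, and countable generating sets for the commutants $\sR_x'$ are given by Borel fields. Consider the set of $(x,X_1,\dots,X_d)$ such that each $X_j$ is a balanced unitary of order $n_j$ in $\sR_x$ and $w(X_1,\dots,X_d)=U_x$. It is defined by countably many Borel conditions, and by Case I it has a non-empty section over every $x$. The Jankov--von Neumann theorem \cite[Theorem 18.1]{kechris} gives a measurable selection, whose direct integrals are the required unitaries.
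\end{proof}

\section{Words and products of symmetries}

Throughout this section, $\sR$ is a type $II_1$ von Neumann algebra.

\subsection{Decomposition of a unitary as a word in four symmetries}

\begin{thm}
\label{thm:words}
Let $w(x,y)$ be a non-trivial element of the free group on $x,y$ whose exponent sums are both zero or both non-zero. For every $U\in\cU(\sR)$, there are symmetries $R_1,R_2,R_3,R_4\in\sR$ with $\tau(R_j)=0$ and
$$U=w(R_1R_2,R_3R_4).$$
\end{thm}
\begin{proof}
By Theorem \ref{thm:main}, it suffices to find a model of orders $(2,2,2,2)$ for $w(x_1x_2,x_3x_4)$. Write $a=\gamma_1\gamma_2$ and $b=\gamma_3\gamma_4$. The images of $\Delta_1+\Delta_2$ and $\Delta_3+\Delta_4$ are
$$(\partial_xw)(a,b)\,(1-a)\qquad\text{and}\qquad(\partial_yw)(a,b)\,(1-b).$$
The real group ring of an ordered group has no zero divisors. So (M3) holds if $a$ and $b$ map to non-trivial elements of a torsion-free nilpotent subgroup of $G$, and one of the two Fox derivatives is non-zero in $\R G$.

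\smallskip
\noindent{\bf Case I:} the exponent sums $m_1$ of $x$ and $m_2$ of $y$ are non-zero.

Consider the Heisenberg group $\Z^2\times\Z$, with the product
$$(v,t)(v',t')=(v+v',\,t+t'+\det(v,v')).$$
Form its semidirect product with the involution $\iota(v,t)=(-v,t)$. Let $\Gamma$ be generated by the four involutions $\gamma_j=(v_j,0)\iota$, where
$$v_1=(m_2,0),\quad v_2=(0,0),\quad v_3=(-m_1,1),\quad v_4=(0,1).$$
Let $Z=\Gamma\cap(\{0\}\times\Z)$. Then $G\subseteq\Z^2\rtimes\{\pm1\}$, and (M1) holds. The elements $a=((m_2,0),0)$ and $b=((-m_1,0),m_1)$ commute, so $w(a,b)=a^{m_1}b^{m_2}=((0,0),m_1m_2)$. This gives (M2). Both $a$ and $b$ have non-zero images in $\Z^2$, and the coefficients of $\partial_xw$ sum to $m_1\ne0$. This gives (M3).

\smallskip
\noindent{\bf Case II:} both exponent sums are zero.

Let $\F$ be the free group on $a,a',b,b'$, with lower central series $\F=\F^{[1]}\supseteq\F^{[2]}\supseteq\cdots$. We use the Magnus expansion $a\mapsto1+A,\dots,b'\mapsto1+B'$ into non-commutative power series. An element $g$ lies in $\F^{[k]}$ exactly when the expansion of $g-1$ has no terms of degree less than $k$, and the groups $\F^{[k]}$ have trivial intersection \cite[Chapter 5]{mks}. Thus the term of degree $k$ embeds $\F^{[k]}/\F^{[k+1]}$ in the additive group of homogeneous polynomials of degree $k$, and the nilpotent groups $\F/\F^{[k]}$ are torsion-free.

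Choose $k\ge2$ with $w(a,b)\in\F^{[k]}\setminus\F^{[k+1]}$, and let $P(A,B)\ne0$ be its term of degree $k$. Every monomial of $P$ contains both $A$ and $B$, because $w(a,1)=w(1,b)=1$. The automorphisms
$$\iota:(a,a',b,b')\mapsto(a^{-1},a'^{-1},b',b),\qquad\iota':(a,a',b,b')\mapsto(a',a,b^{-1},b'^{-1})$$
are commuting involutions. They generate a group $\Pi$ of order four. Let $M\subseteq\F^{[k]}/\F^{[k+1]}$ be the subgroup generated by all $\psi(z)z^{-1}$, with $\psi\in\Pi$ and $z\in\F^{[k]}/\F^{[k+1]}$. It is $\Pi$-invariant and central in $\F/\F^{[k+1]}$. Put
$$\Gamma:=\big((\F/\F^{[k+1]})/M\big)\rtimes\Pi,\qquad Z:=(\F^{[k]}/\F^{[k+1]})/M.$$
Then $Z$ is central and $G=(\F/\F^{[k]})\rtimes\Pi$. The involutions $\gamma_1=a\iota$, $\gamma_2=\iota$, $\gamma_3=b\iota'$, $\gamma_4=\iota'$ generate $\Gamma$ and satisfy (M1). They also satisfy $\gamma_1\gamma_2=a$ and $\gamma_3\gamma_4=b$.

The endomorphism $z\mapsto\prod_{\psi\in\Pi}\psi(z)$ of $\F^{[k]}/\F^{[k+1]}$ is trivial on $M$. It sends $w(a,b)$ to the element represented by
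$$P(A,B)+P(-A,B')+P(A',-B)+P(-A',-B').$$
This polynomial is non-zero, since setting $A'=B'=0$ leaves $P(A,B)$. So $w(a,b)$ has infinite order in $Z$, which is (M2).

Since $k\ge2$, the elements $a$ and $b$ are non-trivial in $\F/\F^{[k]}$. If both Fox derivatives vanished in the group ring of $\F/\F^{[k]}$, their expansions would have no terms of degree less than $k$. The identity
$$w(a,b)-1=(\partial_xw)(a,b)\,(a-1)+(\partial_yw)(a,b)\,(b-1)$$
would then give $P=0$. Hence (M3) holds.
\end{proof}

\begin{cor}
\label{cor:words}
For every non-trivial $w\in\F_d$, the word map $w:\cU(\sR)^d\to\cU(\sR)$ is surjective.
\end{cor}
\begin{proof}
If some letter has exponent sum $m\ne0$, substitute a unitary $m$-th root of the target for that letter, and $I$ for the others. Otherwise substitute $x_j=y^jxy^{-j}$. These elements are free generators of the subgroup they generate, so the resulting word in $x,y$ is non-trivial. Both its exponent sums are zero, and Theorem \ref{thm:words} applies.
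\end{proof}

\subsection{Factors with prescribed orders or traces}
The four-symmetry theorem is the case $(2,2,2,2)$ of the next result. For scalar unitaries on an infinite-dimensional Hilbert space, with $d=3$, sufficiency of the same inequality is due to Yakymenko \cite{yak}.

\begin{thm}
\label{thm:orders}
Let $n_1,\dots,n_d\ge2$ be integers. If $\sum_j(1-1/n_j)\ge2$, then every unitary in $\sR$ is a product $X_1\cdots X_d$ with $X_j$ balanced of order $n_j$. Otherwise the products $X_1\cdots X_d$ of unitaries with $X_j^{n_j}=I$ are not even norm-dense in $\cU(\sR)$.
\end{thm}
\begin{proof}
Let $\mathbb G=\langle x_1,\dots,x_d\mid x_1^{n_1},\dots,x_d^{n_d}\rangle$ and $w=x_1\cdots x_d$. Let $\mathbb P$ be the polygon group obtained from $\mathbb G$ by adding the relation $w=1$. Classically, $\mathbb P$ is finite if $\sum(1-1/n_j)<2$. Otherwise it is a cocompact discrete group of orientation-preserving isometries of the Euclidean or hyperbolic plane, in which $x_j$ has order $n_j$.

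Suppose that $\sum(1-1/n_j)\ge2$. By Selberg's lemma, $\mathbb P$ has a torsion-free normal subgroup of some finite index $m$. It defines a regular branched covering of the sphere, of degree $m$, by a closed oriented surface of genus $\mathsf g\ge1$. Remove a non-branch point from the sphere and its $m$ preimages from the surface. The preimage $\mathbb K\subseteq\mathbb G$ of our subgroup is the fundamental group of the punctured surface:
$$\mathbb K=\Big\langle a_1,b_1,\dots,a_{\mathsf g},b_{\mathsf g},c_1,\dots,c_m\ \Big|\ \prod_{k=1}^{\mathsf g}a_kb_ka_k^{-1}b_k^{-1}=c_1\cdots c_m\Big\rangle.$$
The element $w$ is the loop around the puncture of the sphere, and the $c_r$ represent its lifts. So each $\mathbb G$-conjugate of $w$ is $\mathbb K$-conjugate to some $c_r$.

Define a homomorphism $\psi$ from $\mathbb K$ to the Heisenberg group as follows. Send every $c_r$ to the central element $z=((0,0),2)$. Send $a_1$ and $b_1$ to $((m,0),0)$ and $((0,1),0)$, whose commutator is $z^m$, and send the other generators to the identity. Every $\mathbb G$-conjugate of $w$ is sent to $z$.

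Let $\Gamma$ be the quotient of $\mathbb G$ by the intersection of the finitely many conjugates of $\ker\psi$. The image of $\mathbb K$ in $\Gamma$ embeds in a finite product of Heisenberg groups, so $\Gamma$ is virtually nilpotent. The image of $w$ has infinite order. It is central, because all conjugates of $gwg^{-1}w^{-1}$ lie in $\ker\psi$ for every $g\in\mathbb G$. Let $Z$ be the subgroup it generates. Then (M2) holds, and (M1) holds because $G$ maps onto $\mathbb G/\mathbb K$.

Here $\Delta_j=w_{j-1}-w_j$, so the right ideal in (M3) contains each $1-w_j$. The elements $g$ for which $1-g$ lies in a given right ideal form a subgroup, and the $w_j$ generate $G$. So our ideal contains $1-g$ for all $g\in G$. The image of $a_1$ in $G$ has infinite order, which gives (M3). Theorem \ref{thm:main} now applies.

Suppose instead that $\mathbb P$ is finite, and that $\lambda I$ is a norm limit of the products in question. Then $\ell^\infty(\sR)/c_0(\sR)$ contains unitaries with $X_j^{n_j}=I$ and $X_1\cdots X_d=\lambda I$. In the group they generate, the central subgroup $\langle\lambda I\rangle$ has some finite index $m$. The transfer $g\mapsto g^m$ is a homomorphism into this subgroup, so $\lambda^mI=X_1^m\cdots X_d^m$ with scalar factors. Hence $\lambda^{mn_1\cdots n_d}=1$. Thus no scalar unitary of infinite order is such a limit.
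\end{proof}

We next determine which traces the symmetries may be required to have. The positive half of the following theorem uses only the case $w=xy$ of Theorem \ref{thm:words}, so it can also be deduced from \cite{wwz}. The negative half is a tracial version of the angle count for reflections in $U(n)$ (cf.\ \cite{dm}).

\begin{thm}
\label{thm:traces}
Let $t_1,\dots,t_k\in[-1,1]$. If $\sum_j|t_j|\le k-4$, then every unitary in $\sR$ is a product $R_1\cdots R_k$ of symmetries with $\tau(R_j)=t_jI$. Otherwise these products are not even norm-dense in $\cU(\sR)$.
\end{thm}
\begin{proof}
Replacing $R_j$ by $-R_j$ only changes the sign of the product, so we may assume that all $t_j\ge0$.

Suppose that $\sum(1-t_j)\ge4$. Lay half-open intervals of lengths $1-t_j$ end to end, and let $\Omega_j$ be their images in $\R/\Z$. Every point lies in at least four of the $\Omega_j$. For $A\subseteq\{1,\dots,k\}$, let $\lambda_A$ be the measure of the set of points which lie in $\Omega_j$ exactly for $j\in A$.

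Let $U\in\cU(\sR)$. Every maximal abelian self-adjoint subalgebra of a type $II_1$ algebra contains a projection of trace $\frac12I$ \cite[Corollary 3.15]{kadison-diag}. By repeated halving and taking suprema, we obtain orthogonal projections $E_A$ commuting with $U$ such that $\tau(E_A)=\lambda_AI$. In each non-zero corner $E_A\sR E_A$, we factor $UE_A$ into $k$ symmetries. For $j\notin A$, the $j$-th factor is $E_A$. For $j\in A$, the factors have trace zero: we choose all but the first four of them arbitrarily, and obtain the first four from Theorem \ref{thm:words}. Summing over $A$ gives $U=R_1\cdots R_k$ with $\tau(R_j)=\sum_{A\not\ni j}\lambda_AI=t_jI$.

Conversely, suppose that the products are norm-dense. For $0<\theta<2\pi$, choose a smooth real $2\pi$-periodic function $h$ with $h'\le1$ and with $h(x)=x$ on $[0,\theta]$. For a unitary $V$ and a projection $E$,
$$\frac d{dx}\tau\big(h(\arg(Ve^{ixE}))\big)=\tau\big(h'(\arg(Ve^{ixE}))E\big)\le\tau(E).$$
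The equality holds for the functions $y\mapsto e^{iny}$ by the trace property, and hence for $h$ by Fourier expansion. Each $R_j$ equals $e^{i\pi E_j}$ for a projection $E_j$ with $\tau(E_j)=\frac12(1-t_j)I$. Integrating along one factor at a time, we get
$$\tau\big(h(\arg(R_1\cdots R_k))\big)\le\frac\pi2\sum_j(1-t_j)I.$$
By norm continuity, the same bound holds for $e^{i\theta}I$, so $\theta\le\frac\pi2\sum(1-t_j)$. Letting $\theta\to2\pi$ gives $\sum(1-t_j)\ge4$.
\end{proof}

Corollary \ref{cor:words} covers all words in unrestricted unitaries, but we have not classified all surjective words in symmetries. Some hypothesis is needed in Theorem \ref{thm:words}, since the spectrum of $(R_1R_2)^m$ is invariant under complex conjugation. The following questions remain.

\begin{qn}
Suppose that exactly one exponent sum of $w(x,y)$ is non-zero, and that $w$ is not conjugate to a power of $x$ or $y$. Does the conclusion of Theorem \ref{thm:words} still hold?
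\end{qn}

\begin{qn}
Suppose that a word, evaluated on symmetries of $\fR$, takes every scalar unitary value. Must it take every unitary value in every type $II_1$ von Neumann algebra?
\end{qn}

\end{document}
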